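\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Memory effects and the homogenization closure of the wave equation in time-varying media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all the homogenization limits of the scalar wave equation $\partial_t(\rho\,\partial_tu)-\dv(a\nabla u)=f$, in any space dimension, when the coefficients may oscillate both in space and in time. Let $(\rho,a)$ range over an open set on which $\rho$ is bounded away from zero, and let $c\in(0,+\infty]$ be the supremum of the speeds $\sqrt{a/\rho}$ on this set. Then the limits of the maps $f\mapsto u$ are exactly the bounded operators on $L^2$ which are causal and do not propagate faster than $c$. This solves, for time-varying acoustic media, the characterization problem posed by Milton and Seppecher.

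The result persists when the contrast vanishes. Every bounded operator with speed at most one is the strong limit of media with $\rho=a$ tending to one in all the H\"older norms of exponent less than one, whereas a Lipschitz bound forces the limit to be the classical wave equation. The proof uses microscopic oscillations which disappear in the limit, but whose coupling with the macroscopic field is critically scaled, so that eliminating them leaves a prescribed memory term.
\end{abstract}

\section{Introduction}

In this paper we identify the macroscopic laws that can govern a scalar wave in a medium whose microstructure changes with time. Such a medium exchanges energy with the wave, and one does not expect its effective behavior to be passive or reciprocal. It must still be linear, the effect must follow the cause, and no signal can travel faster than in the fastest constituent. We prove that there is no other restriction. In particular, an arbitrarily weak modulation of a homogeneous medium can generate any bounded memory term compatible with the light cone.

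\medskip

For static equations, the description of all the limits of homogenization is due to Camar-Eddine and Seppecher, who treated three-dimensional conduction in \cite{CS1} and three-dimensional elasticity in \cite{CS2}. In the introduction of \cite{MS}, Milton and Seppecher proposed the dynamic problem: to characterize the attainable macroscopic equations of acoustics, elastodynamics and electrodynamics, both when the microstructure is independent of time and when it is not. They characterized the responses of discrete networks at a fixed frequency. Guevara Vasquez, Milton and Onofrei \cite{GMO} did so at all frequencies for undamped networks of springs and masses. The networks in these two works do not vary with time.

\medskip

The closure of a set of materials under mixing in space-time was studied by Lurie \cite{Lu1,Lu2}, who looked for the effective local coefficients and determined them for special classes of one-dimensional composites. If the coefficients are uniformly elliptic and uniformly Lipschitz in time, the limit is again a wave equation by the work of Colombini and Spagnolo \cite{CoSp}; see \cite{CCMM1} for coefficients of bounded variation in time. The result closest to ours is that of Casado-D\'{\i}az, Couce-Calvo, Maestre and Mart\'{\i}n-G\'omez \cite{CCMM2}. For an equation with a first-order term, whose coefficients are periodic in space and almost periodic in time, they showed that resonant short waves can leave a non-local term in the limit. Non-local corrections for time-varying media are also derived by D\"oding and Verf\"urth \cite{DV}. These papers compute the effective equation of a given family of media. To our knowledge, the set of all limits had not been determined, even in one space dimension.

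\medskip

Our construction is analogous to the mechanism used by Casado-D\'{\i}az and Hormigo-Molina \cite{CH} for a Stokes fluid with small elastic inclusions. There the inclusions vanish in the limit, but their density and stiffness are scaled so that their vibrations act on the fluid at order one. The limit couples a macroscopic equation with a microscopic evolution. Solving the latter by Duhamel's formula turns the coupling into a memory term. Our problem goes in the opposite direction: the memory term is given, and we design the hidden oscillations that produce it.

\medskip

Heavy inclusions are not available at small contrast, and our hidden oscillations are waves of wavelength of order $\ep$. A first modulation of the medium copies part of the macroscopic field onto a short wave. A brief modulation, depending only on time, reflects this wave and amplifies it. A third one converts it back into a macroscopic source. The amplification is the parametric resonance behind the counterexamples of Colombini, De Giorgi and Spagnolo \cite{CDS}, and the reflection is a time mirror in the spirit of Bacot, Labousse, Eddi, Fink and Fort \cite{BLEFF}. As in \cite{CH}, there is a critical scaling for which the hidden oscillation tends to zero while its effect does not. The information travels along a light ray broken at one point, and such rays fill the light cone.

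\medskip

We obtain three results. Theorem \ref{thm:hom} gives the limit of the above microstructure, with convergence of the solution operators in norm. Theorem \ref{thm:small} shows that every bounded operator with speed at most one is a strong limit of media which converge to the homogeneous one in $C^{0,\delta}$ for all $\delta<1$. The range of $\delta$ is optimal. Theorem \ref{thm:closure} characterizes the closure for a general open set of admissible coefficients, bounded or not. All of them concern the scalar equation and the topology of $L^2$; Remark \ref{rem:scope} lists what they leave open.

\subsection*{Organization of the paper}

Section 2 fixes the notation. Section 3 states the closure problem and defines the microstructure. Section 4 contains the estimates for the time mirrors and for the coefficients. In Section 5 we pass to the limit, show that the resulting memory terms generate all the causal operators, and deduce the characterization.

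\section{Notation}
\begin{itemize}
\item We fix $d\ge1$ and $T>0$, and put $Q_t=(0,t)\times\R^d$, $Q=Q_T$. Points of $Q$ are written $X=(t,x)$, $Y=(s,y)$. We put $\Box=\partial^2_{tt}-\Delta$.
\item $(\cdot,\cdot)$ and $\|\cdot\|$ are the scalar product and the norm of the real space $L^2(Q)$. An \emph{operator} is a bounded linear map of $L^2(Q)$ into itself, and its norm is also written $\|\cdot\|$. Bounded functions are identified with multiplication operators.
\item Operators $G_n$ converge \emph{strongly} (\emph{weakly}) to $G$ if $G_nf\to Gf$ strongly (weakly) in $L^2(Q)$ for every $f\in L^2(Q)$.
\item $\cD(U)$ is the space of smooth functions with compact support in $U$.
\item For $c\in(0,+\infty]$, $\cC_c=\{(t,x):t>|x|/c\}$ is the open forward cone. Thus $\cC_\infty=\{t>0\}$.
\item $\hat u(t,\zeta)=\int u(t,x)e^{-i\zeta\cdot x}dx$ is the Fourier transform in the space variable.
\item $\|\cdot\|_{C^{0,\delta}}$ is the sum of the supremum norm and the H\"older seminorm of exponent $\delta$ in $(t,x)\in\overline Q$.
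\item Constants $C$, and those implicit in $O(\cdot)$, are independent of $\ep$, of $f$, and of the variables $t,s,x,k$. The symbol $O_\ep$ stands for a number with the same independence which tends to zero with $\ep$.
\end{itemize}

\section{Problem setting}

A \emph{medium} is a pair $(\rho,a)$ of smooth functions on $\overline Q$, bounded together with all their derivatives and bounded below by a positive constant. These bounds may depend on the medium. For $f\in L^2(Q)$ we consider
\begin{equation}\label{wave}
\begin{cases}
\partial_t(\rho\,\partial_tu)-\dv(a\nabla u)=f&\text{in }Q,\\
u_{|t=0}=0,\quad \partial_tu_{|t=0}=0&\text{in }\R^d.
\end{cases}
\end{equation}
In acoustics $\rho$ is the compressibility and $1/a$ is the density of the fluid. The same equation describes antiplane shear waves, and planar electromagnetic waves with permittivity $\rho$ and permeability $1/a$.

We say that an operator $G$ is \emph{$c$-causal} if
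\begin{equation}\label{causal}
(Gf,v)=0\quad\text{for all }f,v\in\cD(Q)\text{ such that }(\supp v-\supp f)\cap\overline{\cC_c}=\emptyset.
\end{equation}
This property is preserved by linear combinations and by weak limits. Every $c$-causal operator is $\infty$-causal, and every $\infty$-causal operator satisfies
\begin{equation}\label{volt}
\|Gf\|_{L^2(Q_t)}\le\|G\|\,\|f\|_{L^2(Q_t)},\qquad\forall\,t\in(0,T].
\end{equation}

\begin{theorem}[Existence and finite speed]\label{thm:ex}
For every medium and every $f\in L^2(Q)$, problem \eqref{wave} has a unique solution $u\in C^0([0,T];H^1(\R^d))\cap C^1([0,T];L^2(\R^d))$. The map $G[\rho,a]:f\mapsto u$ is continuous from $L^2(Q)$ into $H^1(Q)$. If $a\le c^2\rho$ in $Q$, then $G[\rho,a]$ is $c$-causal.
\end{theorem}

This is classical (see e.g. \cite[Chapter XXIII]{Ho}). The continuity and the causality follow from Gronwall's lemma after integrating, in $Q_t$ or in a backward cone, the identity
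\begin{equation}\label{energy}
\partial_t\big(\rho|\partial_tu|^2+a|\nabla u|^2\big)-2\dv(a\,\partial_tu\nabla u)=2f\partial_tu-\partial_t\rho\,|\partial_tu|^2+\partial_ta\,|\nabla u|^2.
\end{equation}
We write $G_0=G[1,1]$. It is given by
\begin{equation}\label{G0}
\widehat{G_0f}(t,\zeta)=\int_0^t\frac{\sin(|\zeta|(t-s))}{|\zeta|}\hat f(s,\zeta)\,ds,
\end{equation}
and in particular $\|G_0\|\le T^2/2$.

For $\cU\subset(0,\infty)^2$, the \emph{homogenization closure} ${\rm Cl}(\cU)$ is the set of weak limits of sequences $G[\rho_n,a_n]$, where the media $(\rho_n,a_n)$ take their values in $\cU$. By the Banach--Steinhaus theorem such limits are automatically bounded. Our problem is to determine ${\rm Cl}(\cU)$.

\medskip

Let us describe the memory terms that we will realize first. A \emph{channel} is a quadruple $(t_*,\theta,A,B)$ with
$$t_*\in(0,T),\quad\theta\in S^{d-1},\quad A\in\cD((0,t_*)\times\R^d),\quad B\in\cD((t_*,T)\times\R^d).$$
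Its \emph{elementary operator} is
\begin{equation}\label{elem}
(Eu)(t,x)=B(t,x)\int_0^T(Au)\big(s,x-(2t_*-s-t)\theta\big)\,ds.
\end{equation}
It collects $Au$ along a ray of velocity $\theta$, which turns back at time $t_*$.

From now until Theorem \ref{thm:hom} we fix channels $(t_j,\theta_j,A_j,B_j)$, $1\le j\le m$, with pairwise distinct times $t_j$, and we call $E_j$ their elementary operators. The functions
$$\alpha_j(t,x)=-\int_t^TA_j(s,x+(s-t)\theta_j)\,ds,\qquad\beta_j(t,x)=\int_0^tB_j(s,x+(t-s)\theta_j)\,ds$$
are smooth, have compact support in $\overline Q$, and satisfy
\begin{equation}\label{transp}
(\partial_t+\theta_j\cdot\nabla)\alpha_j=A_j,\qquad(\partial_t-\theta_j\cdot\nabla)\beta_j=B_j.
\end{equation}
For small $\ep>0$ we introduce the scales
\begin{equation}\label{scales}
\ell=|\log\ep|,\qquad\om_j=\frac j\ep,\qquad\tau=\frac1{\ell^2},\qquad g=\frac1{\ep\ell^2}.
\end{equation}
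We take $\ep$ so small that the \emph{windows} $I_j=[t_j-\tau,t_j+\tau]$ are pairwise disjoint and contained in $(0,T)$, that $A_j=\alpha_j=0$ for $t\ge t_j-\tau$, and that $B_j=\beta_j=0$ for $t\le t_j+\tau$.

Fix $\varphi\in\cD(-1,1)$, nonnegative with integral one, and put $\lambda(\sigma)=\tau^{-1}(\log g)\,\varphi(\sigma/\tau)$. Then
\begin{equation}\label{lambda}
\int_\R\lambda\,d\sigma=\log g\le\ell,\qquad\sup\lambda+\int_\R|\lambda'|\,d\sigma\le C\ell^3.
\end{equation}
The time mirrors are given by
\begin{equation}\label{mirror}
\gamma^0_\ep(t)=\exp\Big(\sum_{j=1}^m\frac{\lambda(t-t_j)}{\om_j}\sin\big(2\om_j(t-t_j)\big)\Big),\qquad q_\ep=\frac{(\gamma^0_\ep)''}{\gamma^0_\ep},
\end{equation}
and their action on the wave number $k\ge0$ is described by the equation
\begin{equation}\label{ode}
y''+(k^2-q_\ep)y=0\quad\text{in }[0,T].
\end{equation}
For $k=\om_j$, let $e_j^-$ be the solution of \eqref{ode} which has the same Cauchy data as $e^{-i\om_j(t-t_j)}$ at $t=0$. Let $e_j^+$ be the one which has the same Cauchy data as $e^{i\om_j(t-t_j)}$ at $t=t_j+\tau$. Our medium is $\rho=a=\gamma_\ep^2$, where
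\begin{equation}\label{gamma}
\gamma_\ep(t,x)=\gamma^0_\ep(t)+\ep\ell\sum_{j=1}^m\re\Big[\Big(\frac ij\,\alpha_je_j^--2\beta_je_j^+\Big)e^{i\om_j\theta_j\cdot x}\Big].
\end{equation}

The scales \eqref{scales} can be understood as follows. The second term of \eqref{gamma} acts as an oscillating potential of size $\ell$, which creates short waves of amplitude $\ep\ell$. A mirror multiplies this amplitude by $g$, and the result $1/\ell$ still tends to zero. Its product with the potential, however, is of order one.

\section{A priori estimates}

For $0\le s\le t\le T$ and $k\ge0$, let $S_\ep(t,s,k)$ be the value at time $t$ of the solution of \eqref{ode} with $y(s)=0$, $y'(s)=1$. The next proposition says that the $j$-th mirror only sees the wave numbers close to $\om_j$.

\begin{proposition}\label{prop:ode}
For $\ep$ small enough, we have
\begin{align}
\Big|S_\ep(t,s,k)-\frac{\sin(k(t-s))}k\Big|&\le C\ep\ell^4&&\text{if }k\le\frac1{4\ep},\label{Slow}\\
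\ell^2|S_\ep(t,s,k)|&\le C&&\text{if }k\ge\frac1{4\ep}.\label{Shigh}
\end{align}
Given $R>0$, for $|k-\om_j|\le R$ we have, with constants depending on $R$,
\begin{equation}\label{Sres}
\ell^2S_\ep(t,s,k)=\begin{cases}
O(\ep\ell^2)&\text{if }[s,t]\cap I_j=\emptyset,\\[2pt]
\dfrac1j\sin(k(t_j-s))\cos(k(t-t_j))+O(1/\ell)&\text{if }I_j\subset[s,t].
\end{cases}
\end{equation}
Finally, in $[0,t_j-\tau]$ for the sign $-$ and in $[t_j+\tau,T]$ for the sign $+$,
\begin{equation}\label{epm}
e_j^\pm=e^{\pm i\om_j(t-t_j)}+O(\ep\ell^4),\qquad(e_j^\pm)'=\pm i\om_je^{\pm i\om_j(t-t_j)}+O(\ell^4).
\end{equation}
\end{proposition}

\begin{proof}
Put $h=(\gamma^0_\ep)'/\gamma^0_\ep$, so that $q_\ep=h'+h^2$ and $|h|\le C\ell^3$. If $y$ is a real solution of \eqref{ode} with $k>0$, then $z=y'-hy+iky$ satisfies
$$z'=ikz-h\bar z,\qquad y=\frac{\im z}k,\qquad y'=\re z+hy.$$
Outside the windows $h=0$, and $e^{-ikt}z$ is constant. In $I_j$ we set $\sigma=t-t_j$ and $Z=e^{-ik\sigma}z$. By \eqref{mirror}, $Z'=\nu\bar Z$ with
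$$\nu=-\lambda e^{2i(\om_j-k)\sigma}-\lambda e^{-2i(\om_j+k)\sigma}-\frac{\lambda'}{\om_j}\sin(2\om_j\sigma)e^{-2ik\sigma}.$$
We call $I_j$ \emph{resonant} if $|k-\om_j|<1/(2\ep)$. For each $k$ at most one window is resonant. Let $\nu_0$ be the first term of $\nu$ if $I_j$ is resonant, and $\nu_0=0$ otherwise. By \eqref{lambda} and an integration by parts, the function $M(t)=\int_{t_j-\tau}^t(\nu-\nu_0)$ satisfies $|M|\le C\ep\ell^3$. The new unknown $U=Z-M\bar Z$ solves $U'=\nu_0\bar Z-M\bar\nu Z$. Since $\int_{I_j}(|\nu|+|\nu_0|)\le C\ell$, we get
\begin{equation}\label{normal}
|U-Z|\le C\ep\ell^3|Z|,\qquad|U'-\nu_0\bar U|\le r|U|,\qquad\text{with }r\geq 0,\ \int_{I_j}r\,dt\le C\ep\ell^4.
\end{equation}
Gronwall's lemma now gives two estimates. If $(s,t)$ meets no resonant window, then
\begin{equation}\label{nonres}
|z(t)-e^{ik(t-s)}z(s)|\le C\ep\ell^4|z(s)|.
\end{equation}
In every case, since $|\nu_0|\le\lambda$ and only one window can be resonant,
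\begin{equation}\label{gain}
|z(t)|\le Cg|z(s)|.
\end{equation}

The solution which defines $S_\ep$ has $z(s)=1$. Thus \eqref{gain} and $\ep\ell^2g=1$ give \eqref{Shigh}. From \eqref{nonres} we obtain the first case of \eqref{Sres}, and \eqref{Slow} for $k\ge1$. For $k\le1$, the functions $v=y/\gamma^0_\ep$ and $p=(\gamma^0_\ep)^2v'$ solve
$$v'=(\gamma^0_\ep)^{-2}p,\qquad p'=-k^2(\gamma^0_\ep)^2v,\qquad v(s)=0,\quad p(s)=\gamma^0_\ep(s),$$
and \eqref{Slow} follows from $\gamma^0_\ep=1+O(\ep\ell^3)$. To get \eqref{epm}, we apply \eqref{nonres} with $k=\om_j$ to the real and imaginary parts of $e_j^\pm$. At the initial point they have $h=0$ and $|z|=\om_j$.

It remains to cross $I_j$ when $|k-\om_j|\le R$. In this case $|\nu_0+\lambda|\le2R\tau\lambda$, and \eqref{normal} gives
$$|U'+\lambda\bar U|\le r_1|U|,\qquad r_1=r+2R\tau\lambda,\qquad\int_{I_j}r_1\,dt\le\frac C\ell.$$
Between two times, the flow of $U'=-\lambda\bar U$ is $U\mapsto e^{-\Lambda}\re U+ie^\Lambda\im U$, where $\Lambda$ is the integral of $\lambda$ between these times. Its norm is $e^\Lambda$. By \eqref{normal}, the norm of the exact flow is at most $Ce^\Lambda$. Duhamel's formula and \eqref{lambda} then yield
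$$Z(t_j+\tau)=ig\im Z(t_j-\tau)+O(g/\ell)\,|Z(t_j-\tau)|.$$
Using \eqref{nonres} before and after $I_j$, we conclude for $z(s)=1$ that
$$z(t)=ig\sin(k(t_j-s))\,e^{ik(t-t_j)}+O(g/\ell).$$
Since $\ell^2g/k=1/j+O(\ep)$, this proves the second case of \eqref{Sres}.
\end{proof}

Let $H_\ep$ be the solution operator of $\Box-q_\ep$ with zero initial data. It is given by \eqref{G0} with the kernel $S_\ep(t,s,|\zeta|)$. Let $P_\ep$ be the orthogonal projection on the frequencies $|\zeta|\le1/(4\ep)$, and put
$$H^l_\ep=H_\ep P_\ep,\qquad H^h_\ep=H_\ep(I-P_\ep).$$
These operators are $\infty$-causal and commute with $P_\ep$. The kernel in \eqref{G0} is at most $4\ep$ for $|\zeta|\ge1/(4\ep)$. Hence \eqref{Slow}, \eqref{Shigh} and Plancherel's theorem give
\begin{equation}\label{Hest}
\|H^l_\ep-G_0\|\le C\ep\ell^4,\qquad\|H^h_\ep\|\le C\ell^{-2}.
\end{equation}

\begin{proposition}\label{prop:coef}
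The function \eqref{gamma} satisfies
\begin{equation}\label{holder}
\|\gamma_\ep-1\|_{C^{0,\delta}}\le C\ep^{1-\delta}\ell^3,\qquad\forall\,\delta\in[0,1).
\end{equation}
Moreover $\Box\gamma_\ep/\gamma_\ep=q_\ep+V_\ep$, where
\begin{equation}\label{VW}
V_\ep=\ell W_\ep+O(\ep\ell^5),\qquad
W_\ep=2\re\sum_{j=1}^m\big(A_je^{-i\om_j(t-t_j)}-2ijB_je^{i\om_j(t-t_j)}\big)e^{i\om_j\theta_j\cdot x},
\end{equation}
and
\begin{equation}\label{PVP}
\|P_\ep V_\ep P_\ep\|\le C\ep\ell^5.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{lambda} and \eqref{epm}, we have $|\gamma_\ep-1|\le C\ep\ell^3$ and $|\nabla_{t,x}\gamma_\ep|\le C\ell^3$. This gives \eqref{holder}. Since $e_j^-$ solves \eqref{ode} with $k=\om_j$, relations \eqref{epm} and \eqref{transp} give
\begin{align*}
(\Box-q_\ep)\big(\alpha_je_j^-e^{i\om_j\theta_j\cdot x}\big)
&=\big(e_j^-\Box\alpha_j+2(e_j^-)'\partial_t\alpha_j-2i\om_je_j^-\theta_j\cdot\nabla\alpha_j\big)e^{i\om_j\theta_j\cdot x}\\
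&=-2i\om_jA_je^{-i\om_j(t-t_j)}e^{i\om_j\theta_j\cdot x}+O(\ell^4).
\end{align*}
In the same way,
$$(\Box-q_\ep)\big(\beta_je_j^+e^{i\om_j\theta_j\cdot x}\big)=2i\om_jB_je^{i\om_j(t-t_j)}e^{i\om_j\theta_j\cdot x}+O(\ell^4).$$
As $(\Box-q_\ep)\gamma^0_\ep=0$, we obtain $(\Box-q_\ep)\gamma_\ep=\ell W_\ep+O(\ep\ell^5)$. Dividing by $\gamma_\ep$ proves \eqref{VW}.

Each exponential $e^{\pm i\om_j\theta_j\cdot x}$ shifts the frequency by at least $1/\ep$. Therefore only the frequencies $|\zeta|\ge1/(2\ep)$ of $A_j$ and $B_j$ contribute to $P_\ep W_\ep P_\ep$. These functions belong to $\cD(Q)$, so $\|P_\ep W_\ep P_\ep\|\le C\ep$, and \eqref{PVP} follows.
\end{proof}

\section{The homogenization results}

We first pass to the limit for the medium \eqref{gamma} (Theorem \ref{thm:hom}), and then solve the closure problem (Theorems \ref{thm:small} and \ref{thm:closure}). Both steps use the following compactness lemma for the equation $\Box u+Ku=f$.

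\begin{lemma}\label{lem:stab}
If $K$ is an $\infty$-causal operator, then $I+G_0K$ is invertible, and the norm of its inverse is bounded in terms of $T$ and of an upper bound for $\|K\|$. Put
$$G_K=(I+G_0K)^{-1}G_0.$$
Let $K_n$ be a bounded sequence of $\infty$-causal operators such that $K_n=\chi K_n\chi$, where $\chi(x)$ is the characteristic function of a fixed ball. If $K_n\to K$ weakly, then $\|G_{K_n}-G_K\|\to0$.
\end{lemma}

\begin{proof}
For $\mu>0$ we use the equivalent norm
$$\|u\|_\mu^2=\|e^{-\mu t}u\|^2=e^{-2\mu T}\|u\|^2+2\mu\int_0^Te^{-2\mu t}\|u\|^2_{L^2(Q_t)}dt.$$
By \eqref{volt}, $\|Ku\|_\mu\le\|K\|\,\|u\|_\mu$. The kernel in \eqref{G0} is bounded by $t-s$, so Young's inequality gives $\|G_0u\|_\mu\le\mu^{-2}\|u\|_\mu$. For $\mu^2>2\|K\|$, the Neumann series proves the first assertion.

For the second one, $K$ is $\infty$-causal and $K=\chi K\chi$. Using $G_K=G_0(I-KG_K)$, we have
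$$G_{K_n}-G_K=-(I+G_0K_n)^{-1}\,(G_0\chi)(K_n-K)(\chi G_0)\,(I-KG_K).$$
Both $G_0$ and its adjoint, which solves the backward problem, map $L^2(Q)$ continuously into $H^1(Q)$. By Rellich's theorem $\chi G_0$ and $G_0\chi$ are compact. Hence $(G_0\chi)(K_n-K)(\chi G_0)$ tends to zero in norm.
\end{proof}

The memory term comes from the following operator, which creates the short waves, propagates them and converts them back.

\begin{lemma}\label{lem:weak}
The operators $K_\ep=-\ell^2W_\ep H^h_\ep W_\ep$ are uniformly bounded and converge weakly to $\sum_{j=1}^mE_j$.
\end{lemma}

\begin{proof}
The bound follows from \eqref{Hest}, so it is enough to test with $u,v\in\cD(Q)$. Write
$$W_\ep u=2\re\sum_jF_j^ue^{i\om_j\theta_j\cdot x},\qquad F_j^u=\big(A_je^{-i\om_j(t-t_j)}-2ijB_je^{i\om_j(t-t_j)}\big)u,$$
and similarly for $v$. The functions $\widehat{F_j^u}$ and $\widehat{F_j^v}$ decay faster than any power of $|\zeta|$, uniformly in $t$ and $\ep$. The $2m$ vectors $\pm\om_j\theta_j$ are at distance at least $1/\ep$ from each other, and the kernel of $\ell^2H^h_\ep$ is bounded by \eqref{Shigh}. Hence, when we compute $\ell^2(H^h_\ep W_\ep u,W_\ep v)$ by Plancherel's theorem, the products of terms with different vectors tend to zero. With $k_j=|\om_j\theta_j+\zeta|$, we get
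\begin{equation}\label{planch}
(K_\ep u,v)=-\frac2{(2\pi)^d}\re\sum_j\int_{\{k_j>\frac1{4\ep}\}}\iint_{\{s<t\}}\ell^2S_\ep(t,s,k_j)\,\widehat{F_j^u}(s,\zeta)\,\overline{\widehat{F_j^v}(t,\zeta)}\,ds\,dt\,d\zeta+o(1).
\end{equation}
By dominated convergence we may pass to the limit for fixed $\zeta$. Then $k_j-\om_j\to\theta_j\cdot\zeta$, and \eqref{Sres} applies. The terms which contain $A_j$ twice, or $B_j$ twice, tend to zero by the first case of \eqref{Sres}. The term with $B_j$ at time $s$ and $A_j$ at time $t$ vanishes because $s<t$.

In the remaining term put $\sigma=t_j-s$ and $\sigma'=t-t_j$. Up to $O(1/\ell)$, the factor which multiplies $\widehat{A_ju}(s,\zeta)\,\overline{\widehat{B_jv}(t,\zeta)}$ is
\begin{multline*}
2i\sin(k_j\sigma)e^{i\om_j\sigma}\cos(k_j\sigma')e^{-i\om_j\sigma'}\\
=\frac12\big(e^{i(k_j+\om_j)\sigma}-e^{-i(k_j-\om_j)\sigma}\big)\big(e^{i(k_j-\om_j)\sigma'}+e^{-i(k_j+\om_j)\sigma'}\big).
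\end{multline*}
By the Riemann--Lebesgue lemma, it can be replaced in the limit by $-\frac12e^{-i(\sigma-\sigma')\theta_j\cdot\zeta}$. Since $\sigma-\sigma'=2t_j-s-t$, the right-hand side of \eqref{planch} converges to
$$\sum_j\int_0^T\!\!\int_0^T\!\!\int_{\R^d}(A_ju)\big(s,x-(2t_j-s-t)\theta_j\big)(B_jv)(t,x)\,dx\,ds\,dt=\sum_j(E_ju,v).\qedhere$$
\end{proof}

\begin{theorem}\label{thm:hom}
Let $\gamma_\ep$ be defined by \eqref{gamma}, and let $K=\sum_{j=1}^mE_j$. Then
\begin{equation}\label{normconv}
\big\|G[\gamma_\ep^2,\gamma_\ep^2]-G_K\big\|\to0.
\end{equation}
The limit $u=G_Kf$ is the first component of the solution of the coupled system
\begin{equation}\label{twoscale}
\begin{cases}
\displaystyle\Box u+\sum_{j=1}^mB_jz_j=f&\text{in }Q,\\
\partial_tz_j+\theta_j\cdot\nabla z_j=A_ju&\text{in }(0,t_j)\times\R^d,\\
\partial_tz_j-\theta_j\cdot\nabla z_j=0&\text{in }(t_j,T)\times\R^d,\\
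u_{|t=0}=\partial_tu_{|t=0}=z_{j|t=0}=0&\text{in }\R^d,
\end{cases}
\end{equation}
with $z_j\in C^0([0,T];L^2(\R^d))$.
\end{theorem}

\begin{proof}
Solving the equations for $z_j$ along their characteristics gives $B_jz_j=E_ju$. Thus \eqref{twoscale} is equivalent to $\Box u+Ku=f$ with zero initial data, and we only have to prove \eqref{normconv}.

Let $u_\ep=G[\gamma_\ep^2,\gamma_\ep^2]f$ and $w=\gamma_\ep u_\ep$. Liouville's identity
$$\partial_t(\gamma_\ep^2\partial_tu_\ep)-\dv(\gamma_\ep^2\nabla u_\ep)=\gamma_\ep\Box w-w\,\Box\gamma_\ep$$
and Proposition \ref{prop:coef} show that
$$w=H_\ep F,\qquad F=f/\gamma_\ep+V_\ep w.$$
We split $w=w^l+w^h$, with $w^l=H^l_\ep F$ and $w^h=H^h_\ep F$, and we eliminate $w^h$. By \eqref{Hest} and \eqref{VW}, $\|V_\ep\|\le C\ell$ and $\|V_\ep H^h_\ep\|\le C/\ell$. Therefore $D_\ep=(I-V_\ep H^h_\ep)^{-1}$ exists, $\|D_\ep-I\|\le C/\ell$, and
$$F=D_\ep\big(f/\gamma_\ep+V_\ep w^l\big).$$
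We have
$$D_\ep V_\ep=V_\ep+V_\ep H^h_\ep V_\ep+(V_\ep H^h_\ep)^2D_\ep V_\ep.$$
The last term has norm at most $C/\ell$, and the second one differs from $-K_\ep$ by at most $C\ep\ell^4$. Consequently
\begin{equation}\label{F}
F=f+V_\ep w^l-K_\ep w^l+R_\ep,\qquad\|R_\ep\|\le\frac C\ell\big(\|f\|+\|w^l\|\big).
\end{equation}
Applying $H^h_\ep$ to \eqref{F}, we get
\begin{equation}\label{wh}
\|w^h\|\le\frac C\ell\big(\|f\|+\|w^l\|\big).
\end{equation}
We now apply $H^l_\ep$ to \eqref{F}. The large term is harmless, because $H^l_\ep V_\ep w^l=H^l_\ep(P_\ep V_\ep P_\ep)w^l$. By \eqref{Hest} and \eqref{PVP},
$$\big\|(I+G_0K_\ep)w^l-G_0f\big\|\le O_\ep\big(\|f\|+\|w^l\|\big).$$
The operators $K_\ep$ are $\infty$-causal, and $W_\ep$ vanishes for $x$ outside a fixed ball. By Lemma \ref{lem:weak}, they satisfy the assumptions of Lemma \ref{lem:stab}. This gives first $\|w^l\|\le C\|f\|$ for small $\ep$, and then $\|w^l-G_Kf\|\le O_\ep\|f\|$. Together with \eqref{wh} and \eqref{holder}, this proves \eqref{normconv}.
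\end{proof}

We turn to the inverse problem. Let $\cA$ be the set of operators $G$ for which there are media $(\gamma_n^2,\gamma_n^2)$ such that
$$\big\|G[\gamma_n^2,\gamma_n^2]-G\big\|\to0,\qquad\|\gamma_n-1\|_{C^{0,\delta}}\to0,\quad\forall\,\delta<1.$$
A diagonal argument shows that $\cA$ is closed for the operator norm. We call an operator \emph{$c$-regular} if it has an integral kernel $\kappa\in\cD(Q\times Q)$ such that $X-Y\in\cC_c$ for all $(X,Y)\in\supp\kappa$.

\begin{proposition}\label{prop:reg}
If $\Sigma$ is $1$-regular, then $G_0+\Sigma\in\cA$.
\end{proposition}

\begin{proof}
{\it Step 1.} We show that $G_K\in\cA$ for every finite sum $K$ of elementary operators. If the times $t_j$ are distinct, this is Theorem \ref{thm:hom}. Otherwise we move them slightly and keep $\theta_j,A_j,B_j$ fixed. The operator \eqref{elem} depends on $t_*$ continuously in the strong sense and with bounded norm, so Lemma \ref{lem:stab} applies.

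\medskip\noindent
{\it Step 2.} Let $t_*\in(0,T)$ and $\theta\in S^{d-1}$, and let $b(t,x,s)$ be continuous with compact support in $(t_*,T)\times\R^d\times(0,t_*)$. Put
\begin{equation}\label{broken}
(L u)(t,x)=\int_0^Tb(t,x,s)\,u\big(s,x-(2t_*-s-t)\theta\big)\,ds.
\end{equation}
Then $\|L\|\le T\sup|b|$. The function $b$ is a uniform limit of finite sums of products $B(t,x)A^0(s)$, with $B\in\cD((t_*,T)\times\R^d)$ and $A^0\in\cD(0,t_*)$, all supported in a fixed compact set. Each product gives an elementary operator: take $A(s,y)=A^0(s)\eta(y)$, with a fixed $\eta\in\cD(\R^d)$ equal to one on a large ball. By Step 1 and Lemma \ref{lem:stab}, $G_K\in\cA$ for every finite sum $K$ of operators of the form \eqref{broken}.

\medskip\noindent
{\it Step 3.} Let $K$ be $1$-regular, with kernel $\kappa$. In the integral which defines $Ku$ we write $y=x-r\theta$, with $r\in\R$ and $\theta\in S^{d-1}$. Then $dy=\frac12|r|^{d-1}dr\,d\theta$, where $d\theta$ is the counting measure if $d=1$. Next we substitute $r=2t_*-s-t$. On the support of $\kappa$ we have $|r|<t-s$, which is equivalent to $s<t_*<t$. We obtain
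$$(Ku,v)=\int_{S^{d-1}}\int_0^T(L_{\theta,t_*}u,v)\,dt_*\,d\theta,$$
where $L_{\theta,t_*}$ is the operator \eqref{broken} with
$$b(t,x,s)=|r|^{d-1}\kappa(t,x,s,x-r\theta),\qquad r=2t_*-s-t.$$
The operators $L_{\theta,t_*}$ are uniformly bounded and $\infty$-causal, they satisfy $L_{\theta,t_*}=\chi L_{\theta,t_*}\chi$ for a fixed ball, and they depend on $(\theta,t_*)$ continuously in the weak sense. Hence the Riemann sums of the above integral satisfy the assumptions of Lemma \ref{lem:stab} and converge weakly to $K$. By Step 2, $G_K\in\cA$.

\medskip\noindent
{\it Step 4.} It remains to find a $1$-regular $K$ with $G_K=G_0+\Sigma$. Let $N$ be the $1$-regular operator whose kernel is obtained by applying $\Box_X\Box_Y$ to the kernel of $\Sigma$. Integrating by parts, we get $NG_0f=\Box\Sigma f$. Since $\Sigma f\in\cD(Q)$, it follows that $G_0NG_0=\Sigma$.

If $N_1,N_2$ are $1$-regular with kernels $\kappa_1,\kappa_2$, then $N_1G_0N_2$ has the kernel $\big(G_0\kappa_2(\cdot,Y),\kappa_1(X,\cdot)\big)$. It is again $1$-regular, because $G_0$ is $1$-causal and $\cC_1+\overline{\cC_1}\subset\cC_1$. Moreover, $t-s$ is bounded below by a positive constant on the support of the kernel of $N$, so $G_0N$ is nilpotent. Thus
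$$K=-N(I+G_0N)^{-1}=-N+NG_0N-NG_0NG_0N+\cdots$$
is a finite sum and is $1$-regular. Since $G_0+\Sigma=(I+G_0N)G_0$, we have
$$G_0K(G_0+\Sigma)=-G_0NG_0=-\Sigma.$$
This means that $(I+G_0K)(G_0+\Sigma)=G_0$, that is, $G_K=G_0+\Sigma$.
\end{proof}

\begin{lemma}\label{lem:moll}
Let $c\in(0,+\infty]$ and let $G$ be $c$-causal. There are $c$-regular operators $\Sigma_n$, with $\|\Sigma_n\|\le\|G\|$, which converge strongly to $G$. If $G$ is compact, they converge in norm.
\end{lemma}

\begin{proof}
Take $\psi_n\in\cD(\cC_c\cap B(0,1/n))$, nonnegative with integral one. Let $J_nf$ be the restriction to $Q$ of $\psi_n*f$, where $f$ is extended by zero. Take $\eta_n\in\cD(Q)$ with $0\le\eta_n\le1$, supported at distance greater than $1/n$ from $\partial Q$, and tending to one pointwise. Put
$$\Sigma_n=\eta_nJ_nGJ_n\eta_n.$$
The operators $\eta_n$, $J_n$ and their adjoints are contractions and converge strongly to $I$. This gives the bound and both convergences. The kernel of $\Sigma_n$ is
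$$\eta_n(X)\eta_n(Y)\big(G\psi_n(\cdot-Y),\psi_n(X-\cdot)\big),$$
which belongs to $\cD(Q\times Q)$. By \eqref{causal}, it vanishes unless $X-Y$ lies in the set $\overline{\cC_c}+\supp\psi_n+\supp\psi_n$, which is closed and contained in $\cC_c$.
\end{proof}

\begin{theorem}[Vanishing contrast]\label{thm:small}
For an operator $G$, the following assertions are equivalent.
\begin{itemize}
\item[(i)] $G$ is the weak limit of a sequence $G[\rho_n,a_n]$ with $a_n\le\rho_n$.
\item[(ii)] $G$ is $1$-causal.
\item[(iii)] There are media $(\gamma_n^2,\gamma_n^2)$ such that $\|\gamma_n-1\|_{C^{0,\delta}}\to0$ for every $\delta<1$, and
$$G[\gamma_n^2,\gamma_n^2]f\to Gf\quad\text{strongly in }L^2(Q),\qquad\forall\,f\in L^2(Q).$$
\end{itemize}
In (iii) one can require $\|G[\gamma_n^2,\gamma_n^2]\|\le\|G\|+T^2+1$. If $G-G_0$ is compact, one can also require convergence in the operator norm.
\end{theorem}

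\begin{proof}
Clearly (iii) implies (i), and (i) implies (ii) by Theorem \ref{thm:ex}. Assume (ii). Then $G-G_0$ is $1$-causal, and Lemma \ref{lem:moll} gives $1$-regular operators $\Sigma_n$ which converge to it. By Proposition \ref{prop:reg}, we can choose $\gamma_n$ with
$$\|\gamma_n-1\|_{C^{0,1-1/n}}\le\frac1n,\qquad\big\|G[\gamma_n^2,\gamma_n^2]-G_0-\Sigma_n\big\|\le\frac1n.$$
All the assertions follow, because $\|G_0+\Sigma_n\|\le\|G\|+2\|G_0\|\le\|G\|+T^2$.
\end{proof}

\begin{theorem}[The closure]\label{thm:closure}
Let $\cU\subset(0,\infty)^2$ be a nonempty open set such that $\rho\ge\rho_*>0$ for all $(\rho,a)\in\cU$, and let
$$c=\sup_{(\rho,a)\in\cU}\sqrt{a/\rho}\in(0,+\infty].$$
Then ${\rm Cl}(\cU)$ is the set of all $c$-causal operators. Each of them is a strong limit of solution operators of media with values in $\cU$.
\end{theorem}

\begin{proof}
The elements of ${\rm Cl}(\cU)$ are $c$-causal by Theorem \ref{thm:ex}.

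For the converse, let $(\rho_0,a_0)\in\cU$ and $c_0=\sqrt{a_0/\rho_0}$. Dividing \eqref{wave} by $\rho_0$ and changing $x$ into $x/c_0$, we deduce from Theorem \ref{thm:small} that every $c_0$-causal operator $\Sigma$ is the strong limit of a sequence $G[\rho_0\gamma_n^2,a_0\gamma_n^2]$, with $\gamma_n\to1$ uniformly and with norms at most $\|\Sigma\|+(T^2+1)/\rho_*$. Since $\cU$ is open, these media take their values in $\cU$ for large $n$.

Now let $G$ be $c$-causal, and let $\Sigma_n$ be given by Lemma \ref{lem:moll}. A compact subset of $\cC_c$ is contained in $\cC_{c_0}$ for some $(\rho_0,a_0)\in\cU$. Thus the preceding paragraph applies to each $\Sigma_n$, and all the approximating operators have norm at most $\|G\|+(T^2+1)/\rho_*$. The strong topology is metrizable on bounded sets of operators, so a diagonal argument concludes the proof.
\end{proof}

\begin{remark}[Two particular cases]
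Under the usual bounds $\rho_1\le\rho\le\rho_2$, $a_1\le a\le a_2$, with $0<\rho_1<\rho_2$ and $0<a_1<a_2$, the closure is the set of $\sqrt{a_2/\rho_1}$-causal operators. Without any bound on the coefficients, it is the set of all $\infty$-causal operators. In both cases the necessity follows from Theorem \ref{thm:ex}. The sufficiency follows from Theorem \ref{thm:closure}, with $\cU=(\rho_1,\rho_2)\times(a_1,a_2)$ and $\cU=(1,\infty)\times(0,\infty)$ respectively.
\end{remark}

\begin{remark}[Attainable equations]
By Lemma \ref{lem:moll}, a product of $1$-causal operators is $1$-causal. The Neumann series then shows that $G_K$ is $1$-causal whenever $K$ is. Hence a modulation of vanishing contrast produces
$$\partial^2_{tt}u-\Delta u+\int_0^tM(t,s,x)\,u(s,x)\,ds=f$$
for every bounded measurable kernel $M$, with no condition of sign, symmetry or decay. It also produces the wave equation with a constant damping of either sign, the transport equation $\partial_tu+v\cdot\nabla u=f$ for any constant $v$ with $|v|\le1$, and the laws $u=f$ and $u=0$. The solution operator of the heat equation belongs to the closure in Theorem \ref{thm:closure} if and only if $c=+\infty$.
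\end{remark}

\begin{remark}[Optimality]\label{rem:opt}
Assume that $\rho_n,a_n\to1$ uniformly and that $u_n=G[\rho_n,a_n]f$ is bounded in $H^1(Q)$. Then we can pass to the limit in the weak formulation of \eqref{wave}, and $u_n\rightharpoonup G_0f$. By \eqref{energy}, the bound in $H^1(Q)$ holds as soon as $\partial_t\rho_n$ and $\partial_ta_n$ are uniformly bounded. So, in Theorem \ref{thm:small} (iii), the functions $\gamma_n$ cannot be uniformly Lipschitz unless $G=G_0$. Likewise, $u_n$ cannot be bounded in $H^1(Q)$ unless $Gf=G_0f$. At vanishing contrast, the memory is necessarily stored in oscillations of vanishing amplitude and unbounded energy.
\end{remark}

\begin{remark}[Scope]\label{rem:scope}
Our media are smooth, and both coefficients are modulated. We do not treat mixtures of exactly two phases, the modulation of a single coefficient, or the closure at fixed contrast under a uniform bound on the energy. The proof uses Liouville's identity, and for this reason it does not cover the Lam\'e system or the three-dimensional Maxwell system. It does not address the time-independent part of the problem in \cite{MS} either.
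\end{remark}

\begin{thebibliography}{99}

\bibitem{BLEFF} V. Bacot, M. Labousse, A. Eddi, M. Fink, E. Fort. Time reversal and holography with spacetime transformations. {\it Nature Physics} 12 (2016), 972--977.

\bibitem{CS1} M. Camar-Eddine, P. Seppecher. Closure of the set of diffusion functionals with respect to the Mosco-convergence. {\it Math. Models Methods Appl. Sci.} 12 (2002), 1153--1176.

\bibitem{CS2} M. Camar-Eddine, P. Seppecher. Determination of the closure of the set of elasticity functionals. {\it Arch. Ration. Mech. Anal.} 170 (2003), 211--245.

\bibitem{CCMM1} J. Casado-D\'{\i}az, J. Couce-Calvo, F. Maestre, J. D. Mart\'{\i}n-G\'omez. Homogenization and corrector for the wave equation with discontinuous coefficients in time. {\it J. Math. Anal. Appl.} 379 (2011), 664--681.

\bibitem{CCMM2} J. Casado-D\'{\i}az, J. Couce-Calvo, F. Maestre, J. D. Mart\'{\i}n-G\'omez. Homogenization and correctors for the wave equation with periodic coefficients. {\it Math. Models Methods Appl. Sci.} 24 (2014), 1343--1388.

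\bibitem{CH} J. Casado-D\'{\i}az, A. R. Hormigo-Molina. Memory effects in the homogenization of a viscous fluid containing small elastic particles. arXiv:2610.23819 (2026).

\bibitem{CDS} F. Colombini, E. De Giorgi, S. Spagnolo. Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps. {\it Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 6 (1979), 511--559.

\bibitem{CoSp} F. Colombini, S. Spagnolo. On the convergence of solutions of hyperbolic equations. {\it Comm. Partial Differential Equations} 3 (1978), 77--103.

\bibitem{DV} C. D\"oding, B. Verf\"urth. Local and nonlocal homogenization of wave propagation in time-varying media. arXiv:2505.21390 (2025).

\bibitem{GMO} F. Guevara Vasquez, G. W. Milton, D. Onofrei. Complete characterization and synthesis of the response function of elastodynamic networks. {\it J. Elasticity} 102 (2011), 31--54.

\bibitem{Ho} L. H\"ormander. {\it The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

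\bibitem{Lu1} K. A. Lurie. G-closures of material sets in space-time and perspectives of dynamic control in the coefficients of linear hyperbolic equations. {\it Control Cybernet.} 27 (1998), no. 2.

\bibitem{Lu2} K. A. Lurie. {\it An Introduction to the Mathematical Theory of Dynamic Materials}. Springer, 2007.

\bibitem{MS} G. W. Milton, P. Seppecher. Realizable response matrices of multi-terminal electrical, acoustic and elastodynamic networks at a given frequency. {\it Proc. R. Soc. A} 464 (2008), 967--986. arXiv:0712.1066.

\end{thebibliography}
\end{document}
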